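# Asymptotic enumeration of triangulations, maps and Hurwitz covers in arbitrary genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give explicit asymptotic equivalents for the numbers of rooted triangulations and rooted maps, and for the classical Hurwitz numbers, when size and genus tend to infinity together. This includes genus proportional to size, where triangulations had been counted only up to a factor $e^{o(n)}$. The proof uses positive quadratic recursions and their expansion over binary trees.

## 1. Introduction

We study three sequences, called models T, Q and H.

- $\tau(n,g)$ counts rooted triangulations of genus $g$ with $2n$ faces. Loops and multiple edges are allowed.
- $Q(n,g)$ counts rooted maps of genus $g$ with $n$ edges, or equivalently rooted bipartite quadrangulations with $n$ faces.
- $H(n,g)$ is the classical Hurwitz number. It is $1/n!$ times the number of transitive factorizations of the identity of $S_n$ into $r=2n+2g-2$ transpositions.

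### Previous results

For fixed $g$, the asymptotics are due to Bender and Canfield [BC] for Q and to Gao [Ga] for T. For H see [Zv, DYZ].

When $g/n\to\theta$, Budzinski and Louf [BL] proved that
$$\tau(n,g)=n^{2g}e^{nf(\theta)+o(n)}$$
for an explicit $f$. See [BL2] for bipartite maps. In the same regime, Chapuy, Louf and Walsh [CLW] estimated the *unconnected* Hurwitz numbers up to a factor $e^{o(n)}$. A theorem of Louf and Teyssier [LT] gives
$$H(n,g)\sim \frac{2}{n!^2}\binom n2^{r}\qquad\text{if } 2g/n-\log n\to\infty. \tag{1}$$

Bivariate equivalents are known for unicellular maps [EFLW] and one-part monotone Hurwitz numbers [BaL], which satisfy linear recurrences. The recurrences for T, Q and H are nonlinear, and only partial asymptotics were available; see the introduction of [LT].

### New results

Let $y>0$ and $t=\tanh y$. Define $s,z,\mu$ and $A>0$ as follows.

**Model T.**
$$s=\frac{2t(3-2t^2)}{3(1-t^2)},\qquad z=\frac{3\sqrt3\,(1-t^2)}{(3-2t^2)^{3/2}},\qquad \mu=1-\frac{2y}s,$$
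$$A^2=\frac{2t^5}{\pi^3\Delta_T},\qquad \Delta_T=y(3-3t^2+2t^4)-3t+2t^3 .$$

**Model Q.**
$$s=\frac{4t(3-t^2)}{(1-t^2)(3+t^2)},\qquad z=\frac{3(1-t^2)(3+t^2)}{(3-t^2)^2},\qquad \mu=1-\frac{4y}s,$$
$$A^2=\frac{288\,t^5(1-t^2)}{\pi^3(3+t^2)(3-t^2)^2\Delta_Q},\qquad \Delta_Q=y(9-3t^2+11t^4-t^6)-9t+t^5 .$$

**Model H.** With $u=y^2/\sinh^2y$,
$$s=2y,\qquad z=ue^{1-u},\qquad \mu=u+y\coth y-2,\qquad A^2=\frac{2y\,u(1-u)}{\pi^3\,d\mu/dy}.$$

The map $y\mapsto\mu$ is an increasing bijection onto $(0,1)$ in T and Q, and onto $(0,\infty)$ in H (see §3). Choose $y$ so that $\mu=2g/m$, and put
$$\mathcal A(m,g)=A\,m^{-3/2}z^{-m}\Big(\frac m{es}\Big)^{2g}.$$

**Theorem 1.** *Let $n,g\to\infty$. If $(n-2g)/\log n\to\infty$, then*
$$\tau(n,g)\sim\frac6n\,(12\sqrt3)^n\,\mathcal A_T(n+2,g),\qquad Q(n,g)\sim\frac6n\,12^n\,\mathcal A_Q(n+2,g).$$
*If $g=o(n^2)$, then*
$$H(n,g)\sim(2n+2g-2)!\;\frac{e^n}{n^{2}}\,\mathcal A_H(n,g).$$

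The remaining range for maps follows from a character argument in the style of Gamburd [Gm]. Put
$$(d,M,K_n)=\Big(1,\ 6n,\ \frac{(6n-1)!!}{9^n(2n)!}\Big)\text{ in T},\qquad (d,M,K_n)=\big(2,\ 2n,\ (2n-1)!!\big)\text{ in Q}.$$

**Theorem 2.** *Let $n\to\infty$ and suppose that $v=n+2-2g$ satisfies $d\le v=O(\log n)$. Then $\tau(n,g)$, respectively $Q(n,g)$, is asymptotic to*
$$2M^{1-d}K_n\,\frac{(d\log M)^{v-d}}{(v-d)!}\;\Gamma\Big(1+\frac v{d\log M}\Big)^{-d}.$$

Together with the fixed-genus results and (1), these theorems cover every regime with $n\to\infty$ in all three models. We can also locate the point where the formula in (1) breaks down.

**Corollary 3.** *If $r=\frac n2(\log n+\log\log n+c+o(1))$ with $c\in\mathbb R$, then*
$$H(n,g)\sim e^{-e^{-c}}\,\frac2{n!^2}\binom n2^r .$$

### Method

Liu and Xu [LX] showed that the first KdV equation, with the string and dilaton equations, gives a closed positive recursion for intersection numbers. It has a splitting term and a genus-lowering term, and they unrolled it into a sum over weighted binary trees. Our three sequences satisfy known recursions of the same kind, coming from the KP and Toda equations. We use this structure twice.

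1. Positivity gives a comparison principle, which determines the genus generating function at positive arguments.
2. The tree sum exhibits the genus as a mixture of sums of independent Bernoulli variables. This gives a local limit theorem, and hence the individual coefficients.

Checking an approximate solution against a recurrence goes back at least to Bender, Canfield and McKay [BCM]. Its random-walk form for linear recurrences is developed in [EFLW]. Wang et al. [W] recently combined a Painlevé I normalization with a local limit theorem for Weil–Petersson volumes.

Below, $c$ and $C$ denote positive constants that may change from line to line.

## 2. The recursion and the quoted facts

Write $a_n=a_n(x)=\sum_g a(n,g)x^{2g}$, with the following normalizations. We set $\tau(0,g)=Q(0,g)=\delta_{g,0}$.

- T: $a_1=1/\sqrt3$, and $a(n,g)=24(3n-4)(12\sqrt3)^{-n}\tau(n-2,g)$ for $n\ge2$.
- Q: $a_1=2/3$, and $a(n,g)=12^{1-n}(2n-3)Q(n-2,g)$ for $n\ge2$.
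- H: $a(n,g)=e^{-n}n^2H(n,g)/(2n+2g-2)!$ for $n\ge1$.

For $n\ge3$,
$$a_n=\alpha_n\Big[\sum_{k=1}^{n-1}\frac kn\,S(kx)\,a_ka_{n-k}+\beta_nx^2a_{n-2}\Big],\qquad \alpha_n=1+\frac{\alpha}{n-1}, \tag{2}$$
with the following data.

| | $S(s)$ | $\alpha$ | $\beta_n$ | $\gamma$ | $\beta$ | $\kappa$ |
|---|---|---|---|---|---|---|
| T | $1$ | $-1/3$ | $(n-2)(n-\frac83)/12$ | $1/12$ | $14/3$ | $\sqrt{2/3}$ |
| Q | $1$ | $-1/2$ | $(n-3)(n-\frac52)/36$ | $1/36$ | $11/2$ | $2/3$ |
| H | $4\sinh^2(s/2)/s^2$ | $1$ | $0$ | $1/12$ | | $\sqrt2$ |

Thus $\beta_n=\gamma(n^2-\beta n+O(1))$ in T and Q, while $S(s)=1+\gamma s^2+\cdots$ in H.

For T, (2) is the Goulden–Jackson recurrence [GJ]. For Q it is the Carrell–Chapuy recurrence [CC]. For H it is the logarithmic derivative of the Toda equation
$$\sum_n a_nz^n=\frac ze\exp\Big(\sum_kS(kx)a_kz^k\Big);$$
see [Ok, DYZ]. In that model $a_1=e^{-1}$ and $a_2=e^{-2}S(x)$.

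Put $p_n=a_n(0)$ and $b_n=a_n-p_n$, so that $b_1=0$. We use three known facts.

**(F1) Genus zero.** The series $u=\sum p_nz^n$ is given by
$$z=u\sqrt{3-2u}\ \ \text{(T)},\qquad 1-u=\tfrac13w(2+w),\ \ w=\sqrt{1-z}\ \ \text{(Q)},\qquad z=ue^{1-u}\ \ \text{(H)}.$$
This also follows from (2) at $x=0$. In particular $\sum p_n=1$. With $z=e^{-\lambda}$, the function $u=1-\kappa\sqrt\lambda+\cdots$ is analytic in $\sqrt\lambda$ near $0$.

**(F2) Fixed genus** [BC, Ga, Zv, DYZ]. For each $g\ge0$ there is $c_g>0$ with $a(n,g)\sim c_gn^{(5g-3)/2}$. In particular $p_n\asymp n^{-3/2}$.

**(F3) Painlevé I** [Ka, GLM]. Let $\vartheta_0=-1$ and
$$\vartheta_g=\frac{(5g-4)(5g-6)}{48}\,\vartheta_{g-1}+\frac12\sum_{h=1}^{g-1}\vartheta_h\vartheta_{g-h}.$$
Then
$$\vartheta_g\sim\frac{3^{1/4}}{2\pi^{3/2}}\Big(\frac{8\sqrt3}5\Big)^{1/2-2g}\,\Gamma(2g-\tfrac12).$$

Theorem 1 is the assertion that $a(n,g)\sim\mathcal A(n,g)$ under its hypotheses.

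## 3. An approximate solution

We construct functions $\lambda(s)>0$ and $\psi(s)=e^{\ell(s)}$ for $s>0$, and set
$$\phi(s)=\int_0^s\lambda,\qquad \Omega_n=x\,\psi(nx)\,e^{\phi(nx)/x}.$$
Primes denote derivatives in $s$, and $u$ is evaluated at $z=e^{-\lambda}$. For $k\geq1$ put
$$q_k=S(s)p_ke^{-k\lambda},\qquad e_k=\frac{k^2\lambda'}2-k\ell'+\frac\alpha s-k\,\frac{sS'+S-1}{sS}.$$
In T and Q also put
$$q_*=\gamma s^2e^{-2\lambda},\qquad e_*=2\lambda'-2\ell'+\frac{\alpha-\beta}s.$$
All starred terms are absent in H. We require
$$q_*+\sum_kq_k=1,\qquad q_*e_*+\sum_kq_ke_k=0. \tag{3}$$

The first equation reads $1-u=\gamma s^2z^2$ in T and Q, and $u=1/S$ in H. It determines an increasing function $\lambda$, with $\lambda\sim\gamma^2s^4/\kappa^2$ at $0$. We obtain the pairs $(s,z)$ of §1 by substituting
$$u=\frac{3(1-t^2)}{3-2t^2}\ \ \text{(T)},\qquad w=\frac{2t^2}{3-t^2}\ \ \text{(Q)},\qquad s=2y\ \ \text{(H)}.$$

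The second equation determines $\psi$ up to a constant. We normalize by
$$\psi(s)\sim\psi_0s\quad(s\to0),\qquad \psi_0=\sqrt3\,\gamma/\pi .$$

To solve it in T and Q, let $\bar k=2q_*+\sum kq_k=2(1-u)-du/d\lambda$. Differentiation gives
$$\lambda'\bar k=\frac{2(1-u)}s,\qquad \bar k'=\frac{4(1-u)}s-\lambda'\Big(4q_*+\sum k^2q_k\Big).$$
The equation therefore becomes
$$d\log(\psi^2\bar k)=\Big(\frac\alpha{1-u}+2-\beta\Big)d\lambda .$$
In H it says that $\psi^2S^2\,du/d\lambda$ is constant. Integrating, we find
$$\psi^2=\begin{cases}\dfrac{u^3(3-2u)(1-u)}{4\pi^2(4u^2-9u+6)}&\text{(T)},\\[3mm] \dfrac{(1-w)^4(1+w)^2\,w(2+w)}{36\pi^2(1+w+3w^2+w^3)}&\text{(Q)},\\[3mm] \dfrac{u(1-u)}{4\pi^2}&\text{(H)}.\end{cases}$$

These formulas give the following properties.

**(P1)** The functions $\lambda/s^4$ and $\psi/s$ are positive and analytic on $[0,\infty)$, and $\psi$ is bounded.

**(P2)** For $s\ge1/2$ we have $\lambda'',\ell''=O(s^{-2})$. Moreover:

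- In T and Q, $e^\lambda\asymp s$ and $\lambda',\ell'=O(1/s)$. Indeed, $z$ is analytic in $1/s$ with a simple zero at $1/s=0$, and $\psi^2$ is analytic in $z$.
- In H, $e^\lambda\asymp S\asymp e^s/s^2$ and $\lambda',\ell'=O(1)$. Also $(\log S)''=O(s^{-2})$.

Now put $F=\phi/s$ and $\mu=sF'=\lambda-F$. Then $d(s\mu)=s\,d\lambda$, and this identifies $\mu$ with the function in §1. In T and Q,
$$ds-s\,d\lambda=\gamma^{-1/2}z^{-1}\,d\sqrt{1-u},$$
which equals $2\,dy$ and $4\,dy$ respectively. In H, the function of §1 satisfies
$$\frac{d(y\mu)}{dy}=2(1-u)(y\coth y-1)=y\frac{d\lambda}{dy}.$$

We check that $\mu'>0$. In T and Q, $\mu'$ has the sign of $y\,ds/dy-s$. This is a positive multiple of $\Delta_T$ or $\Delta_Q$, and both are positive because $y>t+t^3/3$. In H,
$$\sinh^3y\;\frac{d\mu}{dy}=\sum_{j\ge3}\Big(\frac{9^j-1}4+6j-8j^2\Big)\frac{y^{2j}}{(2j)!}>0 .$$
The explicit formulas also give the following.

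**(P3)** Let $V=s\mu'$. As $s\to0$, $V\sim4\mu\sim\text{const}\cdot s^4$. As $s\to\infty$, $V\sim\mu\sim s/2$ in H, and $V\sim1-\mu\sim\text{const}\cdot(\log s)/s$ in T and Q.

Finally, substitution shows that in each model
$$A^2=\frac{2s\psi^2}{\pi\mu'}. \tag{4}$$

The next two sections prove the following.

**Proposition 4.** *If $x\downarrow0$ and $x^4n^5\to\infty$, then $a_n(x)\sim\Omega_n$. Moreover, for all small $x>0$ we have $b_n\le C\Omega_n$ for every $n$.*

## 4. The window where $x^4n^5$ is bounded

Put $\omega=\gamma/(\kappa\sqrt5)$.

**Lemma 5.** *The series $\Phi(\xi)=\sum_{g\ge1}c_g\xi^{g-1}$ is entire, and $\Phi(\xi)\sim\psi_0e^{\omega^2\xi^2}$ as $\xi\to+\infty$.*

*Proof.* Fix $g\ge1$. By (F2), the coefficient of $x^{2g}$ in (2) gives
$$a(n,g)=\frac12\sum_{h=0}^g\sum_{k=1}^{n-1}a(k,h)\,a(n-k,g-h)+\gamma n^2a(n,g-1)+o\big(n^{(5g-4)/2}\big).$$
In H, the second term arises from $\frac{\gamma}{n}\sum_kk^3a(k,g-1)p_{n-k}$ by dominated convergence. All other contributions of $S-1$ are $O(n^{(5g-5)/2})$. The same bound holds for the contribution of $\alpha_n-1$ in each model.

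Let $B_g=c_g\Gamma(\frac{5g-1}2)$, so that $B_0=-\kappa$. For $g\ge1$ we have $\sum_na(n,g)e^{-n\lambda}\sim B_g\lambda^{(1-5g)/2}$ as $\lambda\downarrow0$. Multiply the displayed identity by $e^{-n\lambda}$, sum over $n$, and move the terms $h=0$ and $h=g$ to the left. Comparing leading terms gives
$$\kappa B_g=\frac12\sum_{h=1}^{g-1}B_hB_{g-h}+\frac\gamma4(5g-4)(5g-6)B_{g-1}.$$
Hence $B_g=\kappa(12\gamma/\kappa)^g\vartheta_g$. By (F3) and Stirling's formula,
$$c_g\sim\frac{\kappa\sqrt{15}}{2\pi}\,\frac{\omega^g}{\Gamma(\frac{g+1}2)} .$$
Since $\sum_{j\ge0}X^j/\Gamma(1+j/2)\sim2e^{X^2}$ as $X\to+\infty$, the lemma follows. ∎

**Lemma 6.** *There is $s_0>0$ such that $b_n\le Cx^2n\exp(Cx^4n^5)$ whenever $nx\le s_0$.*

*Proof.* Let $s=nx\le1$. For suitable $K\ge1$ and $\eta\in(0,1]$, we prove by induction that $b_m\le Kx^2me^{\eta m}$ for all $m\le n$.

Subtract from (2) its value at $x=0$, and use $S(kx)\le1+m^2x^2$. This gives
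$$b_m\le\alpha_m(1+s^2)\sum_{k<m}\big(p_kb_{m-k}+\tfrac12b_kb_{m-k}\big)+Cx^2m^2\big(m^{-3/2}+b_{m-2}\big).$$
Since $\sum p_k=1$ and $p_k\asymp k^{-3/2}$, we have $\sum_{k<m}p_ke^{-\eta k}\le1-c(m^{-1/2}+\sqrt\eta)$. The induction hypothesis therefore yields
$$\frac{b_m}{Kx^2me^{\eta m}}\le1-c\big(m^{-1/2}+\sqrt\eta\big)+C\big(m^{-1}+K^{-1}m^{-1/2}+Ks^2\big).$$

Choose $m_1\geq 3$ so that $C/m\le\frac c2m^{-1/2}$ for $m\ge m_1$. Choose $K\ge2C/c$ so large that $b_m\le Kx^2m$ for $m<m_1$ and $x\le1$. Finally take $\sqrt\eta=CKs^2/c$, which is at most $1$ if $s_0$ is small. The right side is then at most $1$ for $m\geq m_1$. ∎

**Lemma 7.** *There is a constant $C_*$ with the following property. For every $\delta>0$, every sufficiently large $L$, and all $x\le x_0(\delta,L)$,*
$$b_n\le C_*\Omega_n\ \text{ if }x^4n^5\le L,\qquad \Big|\frac{a_n}{\Omega_n}-1\Big|\le\delta\ \text{ if }\frac L{32}\le x^4n^5\le L .$$

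*Proof.* Put $\xi=x^2n^{5/2}$ and
$$\Phi_n(\xi)=\frac{b_n}{x^2n}=\sum_{g\ge1}a(n,g)\,n^{(3-5g)/2}\,\xi^{g-1}.$$
The coefficients are nonnegative and converge to those of $\Phi$. By Lemma 6, $\Phi_n(\xi)$ stays bounded as $n\to\infty$ for each fixed $\xi>0$. Hence $\Phi_n\to\Phi$ locally uniformly.

By (P1), $\Omega_n/(x^2n)\sim\psi_0e^{\omega^2\xi^2}$ as $x\to0$, uniformly for $\xi^2\le L$. Also $p_n/(x^2n)=O(1/\xi)$. Lemma 5 now gives the second assertion.

It also gives the first assertion for $n\ge n_1(L)$, with a constant independent of $L$. For $n<n_1(L)$ and small $x$ we have $\xi\le1$, and Lemma 6 applies. ∎

## 5. The comparison argument

Write $s=nx$, $\bar s=\min(s,1)$ and $\varepsilon_n=n^{-2}\bar s^{-6}$. Pairing $k$ with $n-k$ in (2) gives
$$a_n=\sum_{k\le n/2}W_{n,k}\,a_ka_{n-k}+\alpha_n\beta_nx^2a_{n-2}, \tag{5}$$
where
$$W_{n,k}=\alpha_n\,\frac{(n-k)S(s-kx)+kS(kx)}n,$$
halved when $k=n/2$. Put
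$$\rho_k=\frac{\Omega_{n-k}}{\Omega_n},\qquad P_k=W_{n,k}\,p_k\rho_k,\qquad P_*=\alpha_n\beta_nx^2\rho_2,$$
and set $P_k=0$ for $k>n/2$.

**Lemma 8.** *Uniformly for small $x$ and $x^4n^5\ge2$:*

(a) $\displaystyle\sum_{2\le k\le n/2}W_{n,k}\,\Omega_k\rho_k=O(\varepsilon_n)$;

(b) $\displaystyle P_*+\sum_kP_k=1+O(\varepsilon_n)$;

(c) $\displaystyle 2P_*+\sum_kkP_k\ge c\,\bar s^{-2}$.

*Proof of (a).* Since $\phi$ is convex, the function
$$D_k=\frac{\phi(s)-\phi(kx)-\phi(s-kx)}x$$
is concave in $k$. We have $D_0=0$, and $D_{n/2}=n(F(s)-F(s/2))\ge cn\bar s^4$ by (P3).

If $s\le1$, concavity gives $D_k\ge cks^4$. By (P1), $\Omega_k\rho_k\le Cx^2ke^{-cks^4}$. The sum is therefore $O(x^2s^{-8})=O(\varepsilon_n)$.

If $s\ge1$, then $D_2\ge2\lambda(s)-C$. Since $\lambda(s)\le Cxn$, we also have $D_{n/2}\ge2\lambda(s)+cn$ for small $x$. Concavity gives $D_k\ge2\lambda(s)-C+ck$ for $2\le k\le n/2$. As $\psi(s-kx)/\psi(s)\le e^{Ckx}$, we obtain
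$$e^{\phi(kx)/x}\rho_k\le Ce^{-2\lambda(s)-ck}\qquad(s\ge1,\ 2\le k\le n/2). \tag{6}$$
Now $\psi(kx)\le Ckx$ and $W_{n,k}\le CS(s)$. So the sum is $O(x^2Se^{-2\lambda})$, which is $O(n^{-2})$ by (P2).

*Proof of (b).* Put $Y_k=x(k^2\lambda'/2-k\ell')$. Taylor's formula on $[s/2,s]$, with (P1) and (P2), gives
$$\log\rho_k=-k\lambda+Y_k+O\big(k^2n^{-2}(1+k\bar s^4)\big)\qquad(k\le n/2). \tag{7}$$

*Case 1: $s\le1$, or the model is T or Q.* Here $Y_k=O\big(\frac kn(1+k\bar s^4)\big)$. Both $\rho_k$ and $e^{-k\lambda}$ are $O(e^{-ck\bar s^4})$. Also
$$W_{n,k}=S(s)(1+xe_k-Y_k)+O(k^2/n^2).$$
Apply $|e^X-1-X|\le X^2\max(1,e^X)$ to $X=\log\rho_k+k\lambda$, and absorb powers of $k\bar s^4$ into the exponential. This gives
$$P_k=q_k(1+xe_k)+O\big(p_k\,k^2n^{-2}e^{-ck\bar s^4}\big).$$
The estimate also holds for $k>n/2$, because there the main term is bounded by the error term. Similarly, $P_*=q_*(1+xe_*)+O(n^{-2})$.

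By (3), the main terms sum to $1$. The errors sum to
$$O\Big(n^{-2}\sum_kk^{1/2}e^{-ck\bar s^4}\Big)=O(\varepsilon_n).$$

*Case 2: model H with $s\ge1$.* Now $1/n\le x$, $Y_k=O(k^2x)$ and $e_k=O(k^2)$. Since $S'$ and $S''$ are $O(S(s))$ on $[0,s]$,
$$W_{n,k}=S(s)\big(1+xe_k-Y_k+O(k^2x^2)\big).$$
Using (6), (7) and $S\asymp e^\lambda$, we get
$$P_k=q_k(1+xe_k)+O(x^2e^{-\lambda-ck})\qquad(k\ge2).$$
For $k>n/2$ this again holds trivially, since $kx\geq1/2$. These errors sum to $O(n^{-2})$.

For $k=1$ we have $W_{n,1}=S(s-x)+S(x)/(n-1)$. So (7) and (P2) give $\log(P_1/q_1)=xe_1+O(n^{-2})$. Moreover $q_1=e^{-u}\ge1/e$, and (3) gives
$$q_1e_1=-\sum_{k\ge2}q_ke_k=O(e^{-\lambda}).$$
Hence $xe_1=O(1/n)$ and $P_1=q_1(1+xe_1)+O(n^{-2})$. Summing and using (3) proves (b).

*Proof of (c).* For $s\ge1$ this follows from (b). For $s\le1$ we have $s^{-4}\le n/2$, and $P_k\ge cp_k$ for $k\le s^{-4}$. Thus $\sum kP_k\ge cs^{-2}$. ∎

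**Proof of Proposition 4.** Put $R_n=a_n/\Omega_n$ and
$$h_n=x^{-4}n^{-5}+n^{-1}.$$
By convexity, $h_{n-k}-h_n\ge kn^{-2}\bar s^{-4}$. Lemma 8(c) then gives
$$P_*(h_{n-2}-h_n)+\sum_kP_k(h_{n-k}-h_n)\ge c_1\varepsilon_n. \tag{8}$$

Fix $\delta\in(0,\frac12)$. Let $K$ be a constant, chosen below independently of $\delta$ and $L$. Take $L$ large and then $x$ small, so that Lemma 7 applies and $Kh_n\le\delta$ whenever $x^4n^5\ge L/32$. We claim that
$$|R_n-1|\le2\delta-Kh_n\qquad\text{whenever }x^4n^5\ge L/32. \tag{9}$$

Lemma 7 gives (9) when $x^4n^5\le L$. For larger $n$ we use induction. The hypothesis applies to every index in $[n/2,n)$. Together with Lemma 7, it also gives $b_k\le\max(C_*,2)\,\Omega_k$ for all $k<n$.

Substitute $a_k=p_k+b_k$ in (5), and recall that $b_1=0$. Lemma 8(a) yields
$$R_n=P_*R_{n-2}+\sum_kP_kR_{n-k}+O(\varepsilon_n).$$
The weights are nonnegative, so Lemma 8(b) and (8) give
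$$|R_n-1|\le2\delta-Kh_n-Kc_1\varepsilon_n+C_1\varepsilon_n .$$
Here $C_1$ is independent of $K$, $\delta$ and $L$. Taking $K=C_1/c_1$ closes the induction. Both assertions of the proposition follow from (9) and Lemma 7. ∎

## 6. Binary trees and the proof of Theorem 1

Let $(n,g)$ satisfy the hypotheses of Theorem 1. Define $s$ by $\mu(s)=2g/n$, and put
$$x=s/n,\qquad \sigma^2=nV(s)/4 .$$

By (P3), $x^4n^5=ns^4\ge cg\to\infty$. We also have $x\to0$. In H this follows from $x\le1/n+Cg/n^2$. In T and Q, a subsequence with $x$ bounded below would have $n-2g=n(1-\mu)=O(\log n)$, which is excluded.

Passing to subsequences, we may assume that one of two cases holds.

- **Case I.** The model is H, or $s$ is bounded. Then $\sigma^2\asymp g$.
- **Case II.** The model is T or Q, and $s\to\infty$. Then $\sigma^2\asymp x^{-1}\log s$.

In both cases $\sigma\to\infty$. Let $G$ be the random variable with
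$$\mathbb P(G=h)=\frac{a(n,h)\,x^{2h}}{a_n(x)}.$$
We shall prove that
$$\mathbb P(G=g)\sim(2\pi\sigma^2)^{-1/2}. \tag{10}$$
This suffices. Indeed $nF=n\lambda-2g$, so Proposition 4 and (4) then give
$$a(n,g)\sim x^{1-2g}\,\psi(s)\,e^{nF(s)}\sqrt{\frac{2}{\pi ns\mu'}}=\mathcal A(n,g).$$

### A central limit theorem

Fix $\zeta\in\mathbb R$ and let $\epsilon=\zeta/(2\sigma)$. By (P1)–(P3), $\psi(se^\epsilon)\sim\psi(s)$, and $V(se^{\epsilon'})\sim V(s)$ uniformly for $|\epsilon'|\le|\epsilon|$. In H with $s\ge1$, the first statement uses $s/\sigma\asymp\sqrt x\to0$.

Apply Proposition 4 at $x$ and at $xe^\epsilon$. Taylor's formula gives
$$\log\mathbb E\,e^{\zeta(G-g)/\sigma}=n\big(F(se^\epsilon)-F(s)-\epsilon\mu(s)\big)+o(1)=\zeta^2/2+o(1).$$
Hence $(G-g)/\sigma$ converges in law to a standard normal variable. To deduce (10), we need to dominate its characteristic function.

### Case I

In T and Q, $a_2$ is constant. So we may merge the last term of (2) with the term $k=n-2$. This multiplies that term by $1+\eta_nx^2$, where $0\le\eta_n\le Cn^2$.

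Now iterate (2) until only $a_1$ and $a_2$ remain. As in [LX], this expresses $a_n(x)$ as a sum over binary trees $\mathcal T$. The weight of a tree is a positive constant times a product of factors. In T and Q these have the form $1+\eta_kx^2$ with $k\le n$. In H they have the form
$$S(kx)=\prod_{j\ge1}\Big(1+\frac{k^2x^2}{4\pi^2j^2}\Big)^2 .$$
Choose $\mathcal T$ with probability proportional to its weight. Conditionally on $\mathcal T$, the variable $G$ is then a sum of independent Bernoulli variables.

Let $m_{\mathcal T}$ and $v_{\mathcal T}$ be the conditional mean and variance. We claim that $v_{\mathcal T}\ge c\,m_{\mathcal T}$. In T and Q this holds because $\eta_kx^2\le Cs^2$ is bounded. In H, a factor $S(X)$ contributes mean $m(X)=\frac X2\coth\frac X2-1$ and variance $\frac X2m'(X)$. The ratio of variance to mean is positive and continuous, with limits $1$ at $0$ and $\frac12$ at $\infty$. This proves the claim.

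Let $\mathcal B$ be the event $m_{\mathcal T}<g/4$. Since $\mathbb E(2^G\mid\mathcal T)\le e^{m_{\mathcal T}}$,
$$\mathbb P(G\ge g/2,\ \mathcal B)\le2^{-g/2}e^{g/4}\le e^{-cg}.$$
Thus $\sigma\,\mathbb P(G=g,\mathcal B)\to0$. The central limit theorem gives $\mathbb P(G<g/2)\to0$, so also $\mathbb P(\mathcal B)\to0$.

Outside $\mathcal B$, for $|\theta|\le\pi$,
$$\big|\mathbb E(e^{i\theta G}\mid\mathcal T)\big|\le e^{-v_{\mathcal T}(1-\cos\theta)}\le e^{-c\sigma^2\theta^2}.$$
Fourier inversion and dominated convergence now give
$$\sigma\,\mathbb P(G=g,\mathcal B^c)=\frac1{2\pi}\int_{-\pi\sigma}^{\pi\sigma}\mathbb E\big[e^{i\zeta(G-g)/\sigma}\mathbf 1_{\mathcal B^c}\big]\,d\zeta\longrightarrow\frac1{\sqrt{2\pi}} .$$
This proves (10).

### Case II

Here we follow the largest branch of the tree. For $|\theta|\le\pi$, put $\chi_m=a_m(xe^{i\theta/2})/a_m(x)$. Then $|\chi_m|\le1$ and $\chi_1=1$. By (5),
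$$\chi_m=\varpi_{m,*}\,e^{i\theta}\chi_{m-2}+\sum_{k\le m/2}\varpi_{m,k}\,\chi_k\chi_{m-k}, \tag{11}$$
where
$$\varpi_{m,k}=\frac{W_{m,k}\,a_ka_{m-k}}{a_m},\qquad \varpi_{m,*}=1-\sum_k\varpi_{m,k}\ge0 .$$
For $mx\ge1$, Proposition 4, (P2) and (6) give
$$\varpi_{m,1}\asymp(mx)^{-1},\qquad \varpi_{m,k}\le C(mx)^{-2}e^{-ck}\quad(k\ge2). \tag{12}$$
Fix $s_1\ge2$ such that $\varpi_{m,*}\ge\frac12$ whenever $mx\ge s_1/2$.

Regard the $\varpi$'s as the transition probabilities of a decreasing Markov chain. A $*$-step has length $2$, and a $k$-step has length $k$. Start from $m$ with $mx\ge s_1$, and let $J=\lceil mx\rceil$. For small $x$ we have $2J\le m/2$. Stop the chain as soon as its total displacement $D$ is at least $2J$.

Then $m-D\ge m/4$. There are at most $2J$ steps, so (12) gives
$$\mathbb P(D\ge2J+j)\le Ce^{-cj}. \tag{13}$$
Iterating (11) gives $\chi_m=\mathbb E[Z\chi_{m-D}]$. Here $Z$ is the product of the factors $e^{i\theta}$ and $\chi_k$ collected along the path, so $|Z|\le1$.

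Consider two events, on both of which $D=2J$.

- The path consists of $J$ $*$-steps. This has probability at least $c$ by (12), and $Z=e^{iJ\theta}$.
- The path consists of $J-1$ $*$-steps and two $1$-steps. There are $\binom{J+1}2$ such paths, each of probability at least $cJ^{-2}$. Here $Z=e^{i(J-1)\theta}$.

The two phases differ by $\theta$. Consequently
$$|\chi_m|\le\sum_j\nu_j|\chi_{m-j}|,\qquad 0\le\nu_j\le\mathbb P(D=j),\qquad\sum_j\nu_j\le1-c\theta^2 .$$

We deduce by induction that, for a small constant $\eta>0$,
$$|\chi_m|\le(mx/s_1)^{-\eta\theta^2/x}\qquad\text{for all }m .$$
This is trivial for $mx\le s_1$. For larger $m$, use $\log\frac m{m-D}\le4D/m$. The induction hypothesis and (13) bound the ratio of the left side to the right side by
$$1-c\theta^2+\mathbb E\big[e^{4\eta\theta^2D/(mx)}-1\big]\le1-c\theta^2+C\eta\theta^2\le1 .$$

Taking $m=n$ gives $|\mathbb E\,e^{i\theta G}|\le e^{-c\sigma^2\theta^2}$. Fourier inversion and the central limit theorem yield (10). This completes the proof of Theorem 1. ∎

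### Proof of Corollary 3

Let $Y=(r+2)/n$. The equation $\mu=2g/n$ gives $y=Y+O(Y^2e^{-2Y})$. The exponent $nF(s)-2g\log s$ is stationary at $s=2y$, so evaluating it at $s=2Y$ changes it by $o(1)$. Moreover
$$F(2Y)=1-Y\coth Y+2\log\frac{\sinh Y}Y=1+Y-2\log(2Y)-(2Y+2)e^{-2Y}+O(Ye^{-4Y}).$$
We have $n(2Y+2)e^{-2Y}\to e^{-c}$ and $A\sim(2Y/\pi)^{3/2}e^{-Y}$. Theorem 1 and Stirling's formula give
$$H(n,g)\sim e^{-e^{-c}}\,\frac{e^{-Y}}{\pi n}\Big(\frac{n^2}2\Big)^r\Big(\frac en\Big)^{2n}\sim e^{-e^{-c}}\,\frac2{n!^2}\binom n2^r .\qquad∎$$

## 7. Proof of Theorem 2

A labelled, possibly disconnected map is a pair $(\varphi,\iota)\in S_M^2$ in which $\iota$ is a fixed-point-free involution. In T, $\varphi$ has cycle type $3^{M/3}$; in Q it is arbitrary. There are $M!\,K_n$ such pairs.

Give a pair the weight $N^{\mathrm{cyc}(\varphi\iota)}$ in T and $N^{\mathrm{cyc}(\varphi)+\mathrm{cyc}(\varphi\iota)}$ in Q, where $\mathrm{cyc}$ counts cycles. Let $Z_n(N)$ be the total weight divided by $M!$, and define $L_n(N)$ by
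$$\sum_n L_nX^n=\log\Big(1+\sum_n Z_nX^n\Big).$$
The number we seek is $M\,[N^v]L_n$.

Let $\chi^\nu$ be the irreducible characters of $S_M$, with degrees $f_\nu$. We have the classical expansion
$$N^{\mathrm{cyc}}=\sum_{\nu\vdash M}s_\nu(N)\chi^\nu,\qquad s_\nu(N)=\frac{f_\nu}{M!}\prod_{(i,j)\in\nu}(N+j-i).$$
By orthogonality, $Z_n=K_n\sum_\nu s_\nu(N)^d\varrho_\nu$. Here $\varrho_\nu=\chi^\nu(\varphi)\chi^\nu(\iota)/f_\nu$ in T, and $\varrho_\nu=\chi^\nu(\iota)/f_\nu$ in Q.

We quote two estimates.

- For fixed $k$, $|\chi^\nu(k^{M/k})|\le f_\nu^{1/k+o(1)}$ uniformly in $\nu$ [LS]. Hence $|\varrho_\nu|\le f_\nu^{-1/7}$ for large $M$.
- For fixed $J$ and $\epsilon>0$, $\sum_{\nu_1,\nu_1'\le M-J}f_\nu^{-\epsilon}=O(M^{-J\epsilon})$ [Gm]. Here $\nu'$ is the conjugate partition.

Work uniformly in a fixed complex disc $|N|\le R$, and put $E_n=M^{d(|\operatorname{Re}N|-1)}$. Orthogonality also gives
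$$\sum_\nu|s_\nu(N)|^2=s_{(M)}(|N|^2)\le C|N|^2M^{R^2}.$$
So for a large fixed $J$, the shapes with $\nu_1,\nu'_1\le M-J$ contribute $o(|N|^dE_n)$ to $Z_n/K_n$.

Boundedly many shapes remain. For them the product formula gives $|s_\nu(N)|^d\le C|N|^dE_n$. Also $\varrho_\nu\to0$ unless $\nu=(M)$ or $\nu=(1^M)$, where $\varrho_\nu$ equals $1$ and $(-1)^n$ respectively. With $\Psi(N)=N^dM^{dN}\Gamma(1+N)^{-d}$, we obtain
$$Z_n/K_n=M^{-d}\big(\Psi(N)+(-1)^n\Psi(-N)\big)+o(|N|^dE_n). \tag{14}$$

The sequence $K_nE_n$ has order $n!\,b^nn^a$, with $b$ fixed and $a$ bounded. Therefore
$$\sum_{j=1}^{n-1}K_jE_j\,K_{n-j}E_{n-j}=O(K_nE_n/n).$$
Induction in the identity $L_n=Z_n-\sum_{j<n}\frac jnL_jZ_{n-j}$ gives $L_n=O(|N|^dK_nE_n)$. The same identity then shows that (14) holds with $L_n$ in place of $Z_n$.

Put $j=v-d$ and $\Lambda=d\log M$. Apply Cauchy's formula on the circle $|N|=R_0=(j+1)/\Lambda$, whose radius is bounded. Stirling's formula gives
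$$R_0^{-j}\int_{-\pi}^\pi e^{R_0\Lambda|\cos\theta|}\,d\theta=O(\Lambda^j/j!).$$
So the error in (14) contributes $o(M^{-d}\Lambda^j/j!)$.

The two main terms contribute equally, because $v\equiv n\pmod 2$. In the integral for $[N^v]\Psi$, replacing $\Gamma(1+N)^{-d}$ by its value at $R_0$ causes a relative error $O(R_0/\sqrt{j+1})=o(1)$. Hence
$$M\,[N^v]L_n\sim2M^{1-d}K_n\,\frac{\Lambda^j}{j!}\,\Gamma(1+R_0)^{-d}.$$
Since $R_0-v/\Lambda\to0$, this is Theorem 2. ∎
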